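# Reversed dispersive estimates for Kato-class potentials without a hypothesis on embedded eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta+V$ on $\mathbb R^3$ has no positive eigenvalues for any real $V$ in the Kato-norm closure of the test functions. Hence the reversed-norm wave estimates of Beceanu and Goldberg hold whenever zero is a regular point. We extend these estimates to a larger class, which contains singular measures and non-decaying potentials. We also obtain uniform resolvent bounds for all compactly supported measure potentials of dimension greater than one. The main tool is a Carleman estimate in $L^2(|V|)$ with a bounded weight.

## 1. Introduction

For a function or Radon measure $F$ on $\mathbb R^3$, put
$$IF(x)=\int\frac{|F|(dy)}{|x-y|},\qquad \|F\|_{\mathcal K}=\sup_x IF(x).$$
Let $\mathcal K_0$ be the closure in this norm of the bounded, compactly supported functions. A measure $V$ has *dimension $\alpha$* if it is compactly supported and $|V|(B(x,r))\le Cr^\alpha$ for all $x,r$.

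For $\operatorname{Im}\lambda\ge0$, let $R_0(\lambda)$ have kernel $e^{i\lambda|x-y|}/(4\pi|x-y|)$, and put $T(\lambda)u=R_0(\lambda)(uV)$. Let $\mathcal B$ be the space of bounded Borel functions. We say that *zero is regular* if $1+T(0)$ is injective on $\mathcal B$. This is the usual condition that zero is neither an eigenvalue nor a resonance of $H=-\Delta+V$. Write
$$P_+=1_{[0,\infty)}(H),\qquad S(t)=\frac{\sin(t\sqrt H)}{\sqrt H}P_+,\qquad \dot S(t)=\cos(t\sqrt H)P_+ .$$

### Previous results

Beceanu and Goldberg [2, Theorem 1] proved a family of reversed-norm estimates, such as
$$\|tS(t)f\|_{L^\infty_xL^1_t}\lesssim\|f\|_1,\qquad \|S(t)f\|_{L^\infty_xL^1_t}\lesssim\|f\|_{\mathcal K}.$$
They assume that $V\in\mathcal K_0$, that zero is regular, and that **$H$ has no positive eigenvalues**. The same three hypotheses give the Schrödinger dispersive estimate [1] and the later pointwise bound $\int|S(t,x,y)|\,dt\lesssim|x-y|^{-1}$ of [3].

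The best results I know on the third hypothesis, and on larger classes of potentials, are these.

- Ionescu–Jerison [10] and Koch–Tataru [11] exclude positive eigenvalues under Lebesgue and Sobolev-multiplier conditions.
- For $V\in\mathcal K_0$, it is shown in [4] that the positive eigenvalues are discrete. Their absence is obtained there only under an extra condition, $V\in L^{3/2,\infty}$ or $V\in\dot W^{-1/4,4/3}$.
- For measures of dimension $\alpha>3/2$, Goldberg [9] and Erdoğan–Goldberg–Green [8] prove resolvent and Schrödinger estimates, again assuming that there are no positive eigenvalues. That assumption is verified in [8] for $\alpha>2$.

The extra conditions can fail even for smooth nonnegative potentials. If $0\le\psi\in C_c^\infty$ is nonzero, then $\sum_{j\ge2}(\log j)^{-1}\psi(x-j^2e_1)$ lies in $\mathcal K_0$. It lies neither in $\dot W^{-1/4,4/3}$ nor in any $L^{q,\infty}$ with $q<\infty$.

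### New results

An absolute constant $\varepsilon_0\in(0,1]$ is fixed in Section 4. Call a real Radon measure $V$ **admissible** if there are $0<a\le1\le b$ such that, with $\varepsilon=\varepsilon_0$,
$$\|1_BV\|_{\mathcal K}\le\varepsilon\ \text{ for every ball $B$ of radius $a$},\qquad \|1_{\{|x|\ge b\}}V\|_{\mathcal K}\le\varepsilon. \tag{1}$$
Then $\|V\|_{\mathcal K}\lesssim(b/a)^3$, but $V$ need not be small. Every real $V\in\mathcal K_0$ is admissible, and so is every real measure of dimension $\alpha>1$. One may add to these any real measure of Kato norm less than $\varepsilon_0$, decaying or not.

**Theorem 1.** *Let $V$ be admissible.*

*(a) The spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous. In particular, $H$ has no positive eigenvalues.*

*(b) For real $\lambda\neq0$, the operator $1+T(\lambda)$ is invertible on $\mathcal B$. For every $\lambda_0>0$, the limiting resolvent $R(\lambda)=(1+T(\lambda))^{-1}R_0(\lambda)$ satisfies*
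$$|R(\lambda)f|\le C(a,b,\lambda_0)\,If\qquad(|\lambda|\ge\lambda_0).$$
*One can take $C(a,b,1)=\exp(Cb^5a^{-8})$ with $C$ absolute.*

*(c) If zero is regular, then $|R(\lambda)f|\lesssim If$ uniformly for $\lambda\in\mathbb R$, and $\|S(t)f\|_{L^\infty_xL^2_t}\lesssim\|f\|_2$.*

**Theorem 2.** *Let $V=V_1+V_2$ be admissible, where $V_1$ has dimension $\alpha>3/2$ and $\|V_2\|_{\mathcal K}<4\pi$. Suppose that zero is regular.*

*(a) For $x\ne y$, the kernel of $S$ is a finite measure in $t$, and*
$$\int|S(dt,x,y)|\lesssim|x-y|^{-1},\qquad\int|t|\,|S(dt,x,y)|\lesssim1 .$$
*The kernel $K$ of $\cos(t\sqrt H)H^{-1}P_+$ satisfies $|K|\lesssim(|t|+|x-y|)^{-1}$ and $\int|K|\,dt\lesssim1$.*

*(b) For $f\in C_c^\infty$ and almost every $x$,*
$$\begin{aligned}
\|\dot Sf(x)\|_{L^1_t}+\|Sf(x)\|_{L^\infty_t}&\lesssim I(\nabla f)(x),\\
\|t\dot Sf(x)\|_{L^1_t}+\|tSf(x)\|_{L^\infty_t}&\lesssim\|\nabla f\|_1,\\
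\|\dot Sf(x)\|_{L^\infty_t}&\lesssim I(\Delta f)(x),\\
\|t\dot Sf(x)\|_{L^\infty_t}+\|\dot Sf(x)\|_{L^1_t}+\|Sf(x)\|_{L^\infty_t}&\lesssim\|\Delta f\|_1 .
\end{aligned}$$

*(c) $\|e^{-itH}P_+\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$.*

Since $\|Ig\|_\infty\le\|g\|_{\mathcal K}$ and $\|Ig\|_{\mathcal K^*}\le\|g\|_1$, parts (a) and (b) contain all the estimates of [2, Theorem 1]. The inhomogeneous ones follow from (a) by the inequalities of Minkowski and Young.

**Corollary 3.** *Let $V\in\mathcal K_0$ be real. Then $H$ has no positive eigenvalues. The estimates of [2, Theorem 1], written with $P_+$, hold if and only if zero is regular, and in that case $P_+=P_c$. They hold with no spectral hypothesis when $\|V_-\|_{\mathcal K}<4\pi$, in particular when $V\ge0$.*

I do not obtain the $L^1_t$ estimates for large measures of dimension $1<\alpha\le3/2$. For those, only Theorem 1 is claimed.

The main new ingredient is Theorem 7. Its proof draws on the radial energy method of Cardoso–Vodev [5] and Datchev [6], and on the Koch–Tataru strategy [11] of gluing local critical estimates with an $L^2$ Carleman estimate. Reaching the Kato class through pointwise kernel bounds goes back to Sawyer's work on local unique continuation [12]. Sections 5 and 6 adapt the Wiener-algebra method of [1, 2, 3, 9].

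## 2. Constant-coefficient estimates

In Sections 2 and 3 all implicit constants are absolute. For $k>0$ put
$$\mathcal E(F)=\int IF\,d|F|,\qquad Q(F)=\iint\frac{\sin k|x-y|}{4\pi|x-y|}\,F(dy)\,\overline F(dx).$$
For finite $F$ we have $Q(F)=\frac{k}{16\pi^2}\int_{S^2}|\hat F(k\omega)|^2d\omega$. Thus $0\le Q\le\mathcal E$.

Let $\mu\ge0$. Schur's test and the Cauchy–Schwarz inequality for the Coulomb energy give
$$\mathcal E(h\mu)\le\|\mu\|_{\mathcal K}\|h\|^2_{L^2(\mu)},\qquad \|IF\|_{L^2(\mu)}^2\le\|\mu\|_{\mathcal K}\,\mathcal E(F). \tag{2}$$
Convolution with a nonnegative radial mollifier increases neither $IF$ nor $\mathcal E(F)$. The kernels of $(-\Delta)^{-1}$ and $\operatorname{Im}(-\Delta-c-i\eta)^{-1}$ are bounded by $(4\pi|x-y|)^{-1}$. Therefore, for finite $F$, $c\in\mathbb R$ and $\eta>0$,
$$\int\frac{|\hat F|^2}{|\xi|^2}\,d\xi+\int\frac{\eta\,|\hat F|^2}{(|\xi|^2-c)^2+\eta^2}\,d\xi\lesssim\mathcal E(F). \tag{3}$$

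Let $P=-\Delta-k^2$. For $\mathbf p\in\mathbb R^3\setminus\{0\}$, the operator $P_{\mathbf p}=e^{\mathbf p\cdot x}Pe^{-\mathbf p\cdot x}$ has symbol
$$q(\xi)=|\xi|^2-k^2-|\mathbf p|^2+2i\,\mathbf p\cdot\xi .$$
The function $1/q$ is locally integrable. Its inverse Fourier transform $g$ is Faddeev's Green function.

**Lemma 4.** *We have $|g(x)|\lesssim|x|^{-1}$, uniformly in $k$ and $\mathbf p$.*

*Proof.* Take $\mathbf p=\tau e_1$ with $\tau>0$. Write $x=(x_1,x')$ and $s^2=|\xi'|^2-k^2$, so that $q=(\xi_1+i\tau)^2+s^2$. The inverse transform of $1/q$ in $\xi_1$ is
$$e^{\tau x_1}\frac{e^{-s|x_1|}}{2s}\quad(s>\tau),\qquad e^{\tau x_1}1_{\{x_1<0\}}\frac{\sinh(sx_1)}{s}\quad(s^2<\tau^2).$$
The transform of $\cos(k|x|)/(4\pi|x|)$ in $x'$ is $e^{-s|x_1|}/(2s)$ for $s>0$, and $-\sinh(s|x_1|)/(2s)$ for $s^2<0$. With $J(s)=J_0(|x'|\sqrt{k^2+s^2})$, polar coordinates in $\xi'$ therefore give
$$4\pi g(x)=\int_\tau^\infty e^{-(s-\tau)x_1}J(s)\,ds\qquad(x_1>0),$$
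$$4\pi g(x)=e^{\tau x_1}\Big(\frac{2\cos k|x|}{|x|}-\int_0^\infty e^{sx_1}J(s)\,ds\Big)-\int_0^\tau e^{(\tau-s)x_1}J(s)\,ds\qquad(x_1<0).$$
Since $|J|\le1$, each integral is at most $1/|x_1|$ in absolute value.

Each exponential in an integrand is monotone and at most $1$. By the second mean value theorem, the integrals are also $O(1/|x'|)$ provided that
$$\Big|\int_A J_0\big(\sqrt{c^2+t^2}\big)\,dt\Big|\lesssim1$$
for all $c\ge0$ and all bounded intervals $A\subset[0,\infty)$.

To prove this, put $z=\sqrt{c^2+t^2}$. Where $z\le c+1$, we have $t\le\sqrt{2c+1}$ and $|J_0(z)|\lesssim(1+c)^{-1/2}$, so the contribution is bounded. Where $z\ge c+1$, the integral is
$$\int (zJ_1(z))'\,(z^2-c^2)^{-1/2}\,dz .$$
Integrate by parts and use $|zJ_1(z)|\lesssim z^{1/2}$. The boundary terms are $O((z-c)^{-1/2})$ and the new integrand is $O((z-c)^{-3/2})$. ∎

**Lemma 5.** *Let $\eta>0$ and $M^2=k^2+|\mathbf p|^2+\eta$.*

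*(i) For $F\in C_c^\infty$ there are smooth functions $w,e$ with $P_{\mathbf p}w=F+e$, $|w|\lesssim IF$, and*
$$\eta\|w\|_2^2+\eta M^{-2}\|\nabla w\|_2^2+\eta^{-1}\|e\|_2^2\lesssim\mathcal E(F).$$

*(ii) For $v\in C_c^\infty$ and $\mu\ge0$,*
$$\|v\|^2_{L^2(\mu)}\lesssim\|\mu\|_{\mathcal K}\big(\eta\|v\|_2^2+\eta^{-1}\|P_{\mathbf p}v\|_2^2\big).$$

*Proof.* (i) We average the Green function over the energy. Fix $\psi\in C_c^\infty(0,1)$ with integral $1$, and set
$$\sigma(\xi)=\int\frac{\psi(t)\,dt}{q(\xi)-\eta t},\qquad \hat w=\sigma\hat F,\qquad\hat e=(q\sigma-1)\hat F .$$
Lemma 4, with $k^2+\eta t$ in place of $k^2$, gives $|w|\lesssim IF$.

The Cauchy integral of a test function is $O((1+|\zeta|)^{-1})$ at every nonreal $\zeta$. Apply this to $\psi(t)$ and $t\psi(t)$ at $\zeta=q/\eta$. Almost everywhere,
$$|\sigma|\lesssim\frac1{\eta+|q|},\qquad|q\sigma-1|\lesssim\frac{\eta}{\eta+|q|}.$$
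Now (3), with $c=k^2+|\mathbf p|^2$, bounds $w$, $e$, and the part of $\nabla w$ with $|\xi|\le2M$. For $|\xi|\ge2M$ we have $\eta M^{-2}|\xi|^2|\sigma|^2\lesssim|\xi|^{-2}$, and (3) applies again.

(ii) Take $F=v\mu$. By Parseval's identity, Cauchy–Schwarz and (3),
$$\|v\|^4_{L^2(\mu)}\lesssim\mathcal E(v\mu)\int\eta^{-1}(|q|^2+\eta^2)|\hat v|^2\,d\xi .$$
Conclude by (2). ∎

**Lemma 6.** *Let $F$ be a finite measure, let $\mu\geq 0$, and let $E\in L^2$ be supported in $\{|x|\le L\}$. Then*
$$\int_{|x|\le L}|R_0(k)F|^2dx\lesssim\frac Lk\,\mathcal E(F),\qquad\|R_0(k)E\|^2_{L^2(\mu)}\lesssim\frac Lk\,\|\mu\|_{\mathcal K}\|E\|_2^2 .$$

*Proof.* The second bound follows from the first by duality and (2). For the first, it suffices to show that
$$\Big|\int_{|z|\le L}\frac{e^{ik(|z-x|-|z-y|)}}{|z-x||z-y|}\,dz\Big|\lesssim\frac{L}{k|x-y|}.$$
Use the coordinates $s=|z-x|+|z-y|$, $\theta=|z-x|-|z-y|$, and the angle $\varphi$ about the line through $x$ and $y$. Then
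$$\frac{dz}{|z-x||z-y|}=\frac{ds\,d\theta\,d\varphi}{2|x-y|}.$$
On the ball, $s$ ranges over an interval of length at most $4L$. For fixed $(s,\varphi)$, the point $z$ moves along half an ellipse, which meets the ball in at most three arcs. Hence the $\theta$-integral of $e^{ik\theta}$ is at most $6/k$ in absolute value. ∎

## 3. A Carleman estimate with a bounded weight

**Theorem 7.** *There is an absolute constant $C_0$ with the following property. Let $\mu\ge0$ satisfy (1) for some $\varepsilon>0$, and let $k\ge1$. Then there is a continuous function $\Omega$, with $\exp(-C_0b^5a^{-8})\le\Omega\le1$, such that for all $f\in L^2(\mu)$,*
$$\|\Omega R_0(k)(f\mu)\|^2_{L^2(\mu)}\le C_0\varepsilon^2\|\Omega f\|^2_{L^2(\mu)}+C_0\varepsilon\,Q(f\mu).$$

### Step 1: the weight

Put $\tau=b/a^2$, $r_1=2b$, $r_2=(8\tau)^4r_1$, $r_3=r_2^2/8$ and $L=2r_3$. Define a continuous function of $r=|x|$ by
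$$p(r)=\begin{cases}\tau,&r\le r_1,\\ \tau(r_1/r)^{1/4},&r_1\le r\le r_2,\\ r_3/r^2,&r_2\le r\le r_3,\\ (L-r)/r_3^2,&r_3\le r\le L,\\ 0,&r\ge L.\end{cases}$$
Set
$$\phi(r)=-\int_r^\infty p,\qquad m=\sqrt{k^2+p^2},\qquad\rho=\frac{r+1/\tau}{\sqrt{1+rp}} .$$
Since $p(r_2)=1/8$, inspection of each interval gives
$$r|p'|\le m/4,\qquad r^2|p'|\le4(1+rp),\qquad m\rho\gtrsim1 . \tag{4}$$
By (4), and because $p$ is constant on $[0,r_1]$, the logarithmic derivatives of $m$ and $\rho$ are $O((r+1/\tau)^{-1})$.

Define $\Omega^2=m\rho e^{2\phi}$ for $r\le3L$, and continue $\Omega$ as a constant for $r\ge 3L$. Then $\Omega^2\approx kL$ for $r\ge L$. On $[0,3L]$ we have
$$-r_2\le\phi\le0,\qquad k\le m\le2\tau k,\qquad 1/\tau\le\rho\le4L.$$
Hence $\sup\Omega/\inf\Omega\le\exp(Cb^5a^{-8})$. We divide by $\sup\Omega$ at the end of the proof. Write
$$\|u\|_X^2=\int_{r\le3L}e^{2\phi}\big(|\nabla u|^2+m^2|u|^2\big)dx,\qquad\|u\|_Y=\|e^\phi\rho u\|_2,\qquad\|u\|_Z=\|\Omega u\|_{L^2(\mu)} .$$

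### Step 2: an estimate in $L^2(dx)$

Let $z$ be smooth. Suppose that $Pz=0$ for $r\ge3L$, and that $z=R_0(k)G$ for large $r$, with $G\in C_c^\infty$. We claim that
$$\|z\|_X^2\lesssim\|Pz\|_Y^2+kL\,Q(G). \tag{5}$$

Put $v=re^\phi z$ and $h=-re^\phi Pz$, regarded as functions of $r$ with values in $L^2(S^2)$. Then
$$h=v''-2pv'+(m^2-p')v+r^{-2}\Delta_\omega v .$$
The function $\Phi=\|v'\|^2+m^2\|v\|^2-r^{-2}\|\nabla_\omega v\|^2$ is locally Lipschitz and bounded near $0$. Differentiation gives
$$(r\Phi)'=(1+4rp)\|v'\|^2+(m^2+2rpp')\|v\|^2+r^{-2}\|\nabla_\omega v\|^2+2r\operatorname{Re}\langle h+p'v,v'\rangle .$$
By (4),
$$2rp|p'|\le \tfrac12m^2,\qquad 2r|p'|\|v\|\|v'\|\le\tfrac14\big(m^2\|v\|^2+\|v'\|^2\big).$$
Also $2r\|h\|\|v'\|\le\frac12(1+rp)\|v'\|^2+2\rho^2\|h\|^2$. Therefore
$$(r\Phi)'\ge\tfrac14\big(\|v'\|^2+m^2\|v\|^2+r^{-2}\|\nabla_\omega v\|^2\big)-2\rho^2\|h\|^2 .$$
Integrate over $(0,3L)$. With $y=e^\phi z$ we have $|(ry)'|^2=r^2|y'|^2+(r|y|^2)'$ and $e^\phi|\nabla z|\le|\nabla y|+m|y|$. Thus
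$$\|z\|_X^2\lesssim2\|Pz\|_Y^2+3L\,\Phi(3L).$$
For $r\ge3L$ we have $\Phi'=2r^{-3}\|\nabla_\omega v\|^2\ge0$. As $r\to\infty$, $v=e^{ikr}\hat G(k\omega)/(4\pi)+o(1)$ and $v'=ikv+o(1)$. Hence $\Phi(3L)\le2kQ(G)$, which proves (5).

### Step 3: the covering

By Vitali's lemma, cover $\{r\le2L\}$ by finitely many open balls $B_j=B(x_j,\rho_j/10)$, with $|x_j|\le2L$, such that the balls $B(x_j,\rho_j/50)$ are disjoint. Here $\rho_j=\rho(x_j)$, and we also write $m_j=m(x_j)$.

On $2B_j$ we have $\rho\approx\rho_j$ and $m\approx m_j$. So the balls $2B_j$ have bounded overlap. They all lie in $\{r<3L\}$.

If $|x_j|\le2b$, then $\rho_j=\tau^{-1}\sqrt{1+\tau|x_j|}\le\sqrt3\,a$, so $2B_j$ has radius at most $a$. If $|x_j|\ge2b$, then $2B_j\subset\{r\ge b\}$. In both cases
$$\|1_{2B_j}\mu\|_{\mathcal K}\le\varepsilon. \tag{6}$$

There is an affine function $\ell_j$, with gradient $\mathbf p_j\ne0$, such that
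$$|\mathbf p_j|\lesssim m_j,\qquad |\phi-\ell_j|\lesssim1\ \text{ on }2B_j.$$
If $|x_j|\le1/\tau$, this holds because $\phi$ is $\tau$-Lipschitz and $\rho_j\lesssim1/\tau$. Otherwise $|\nabla^2\phi|\lesssim|p'|+p/r\lesssim\rho_j^{-2}$ on $2B_j$. We then take the first-order Taylor polynomial at $x_j$, perturbing its gradient slightly if it vanishes.

Choose $\chi_j\in C_c^\infty(2B_j)$, equal to $1$ on $B_j$, with $|\nabla^n\chi_j|\lesssim\rho_j^{-n}$ for $n\le2$. Put $B_\infty=\{r>2L\}$. Choose a smooth $\chi_\infty$, equal to $0$ for $r\le L$ and to $1$ for $r\ge3L/2$, with $|\nabla^n\chi_\infty|\lesssim L^{-n}$. Sums over $j$ below include $j=\infty$.

### Step 4: a parametrix

Let $F=\sum_jF_j$ with $F_j\in C_c^\infty(B_j)$, and put $\mathcal E_j=\mathcal E(\Omega F_j)$. We construct smooth functions $w_j,E_j$ with
$$Pw_j=F_j+E_j,\qquad\|w_j\|_Z^2\lesssim\varepsilon\,\mathcal E_j,\qquad\|E_j\|_Y^2\lesssim\mathcal E_j . \tag{7}$$

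For finite $j$, apply Lemma 5(i) to $e^{\ell_j}F_j$, with $\mathbf p=\mathbf p_j$ and $\eta=m_j/\rho_j$. Then $M\lesssim m_j$ and $\mathcal E_j\approx m_j\rho_j\,\mathcal E(e^{\ell_j}F_j)$. Set $w_j=\chi_je^{-\ell_j}w$.

The bound for $\|w_j\|_Z$ follows from the pointwise bound for $w$, together with (2) and (6). The error satisfies
$$e^{\ell_j}|E_j|\lesssim1_{2B_j}\big(|e|+\rho_j^{-1}|\nabla w|+\rho_j^{-1}m_j|w|\big).$$
Hence $\|E_j\|_Y^2\lesssim\rho_j^2\|e\|_2^2+\|\nabla w\|_2^2+m_j^2\|w\|_2^2\lesssim\mathcal E_j$.

For $j=\infty$, set $u_\infty=R_0(k)F_\infty$ and $w_\infty=\chi_\infty u_\infty$. The bound for $\|w_\infty\|_Z$ follows from (1) and (2). We have $E_\infty=[P,\chi_\infty]u_\infty$, and $Pu_\infty=0$ in $\{r<2L\}$. Caccioppoli's inequality and Lemma 6 give
$$\|E_\infty\|_Y^2\lesssim\int_{r\le3L/2}\big(|\nabla u_\infty|^2+L^{-2}|u_\infty|^2\big)\lesssim k^2\int_{r\le2L}|u_\infty|^2\lesssim kL\,\mathcal E(F_\infty)\approx\mathcal E_\infty .$$
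This proves (7).

### Step 5: the remainder

Let $z=R_0(k)F-\sum_jw_j$. Then $Pz=-\sum_jE_j$, and $z=R_0(k)(F-F_\infty)$ for $r\ge3L$. Also $Q(F-F_\infty)\le2Q(F)+2\mathcal E(F_\infty)$. By (5), (7) and bounded overlap,
$$\|z\|_X^2+\|Pz\|_Y^2\lesssim\sum_j\mathcal E_j+kL\,Q(F). \tag{8}$$

For finite $j$, apply Lemma 5(ii) to $e^{\ell_j}\chi_jz$ and the measure $1_{2B_j}\mu$, with $\mathbf p$ and $\eta$ as in Step 4. This gives
$$\|\chi_jz\|_Z^2\lesssim\varepsilon\int_{2B_j}e^{2\phi}\big(m^2|z|^2+|\nabla z|^2+\rho^2|Pz|^2\big)dx .$$

The function $\chi_\infty z-R_0(k)(F-F_\infty)$ has compact support, and $R_0(k)P$ is the identity on $C_c^\infty$. Hence $\chi_\infty z=R_0(k)P(\chi_\infty z)$. The source $P(\chi_\infty z)$ is supported in $\{L\le r\le3L\}$. Lemma 6, for the measure $1_{\{r\ge b\}}\mu$, gives
$$\|\chi_\infty z\|_Z^2\lesssim\varepsilon L^2\|P(\chi_\infty z)\|_2^2\lesssim\varepsilon\big(\|z\|_X^2+\|Pz\|_Y^2\big).$$
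Summing these bounds and using (7) and (8), we obtain
$$\|R_0(k)F\|_Z^2\lesssim\varepsilon\sum_j\mathcal E(\Omega F_j)+\varepsilon\,kL\,Q(F). \tag{9}$$

### Step 6: conclusion

By (2), all terms in Theorem 7 are continuous in $f\in L^2(\mu)$. So we may assume that $f$ is bounded and compactly supported.

Take a partition of unity $(\psi_j)$ subordinate to $(B_j)$ and a nonnegative radial mollifier $\zeta_\delta$. For small $\delta$, (9) applies to $F_j=\zeta_\delta*(\psi_jf\mu)$. Since $\log\Omega$ is uniformly continuous, (1), (2) and (6) give, for small $\delta$,
$$\mathcal E(\Omega F_j)\le4\,\mathcal E(\Omega\psi_jf\mu)\le4\varepsilon\|\Omega\psi_jf\|^2_{L^2(\mu)}.$$
As $\delta\to0$, we have $Q(F)\to Q(f\mu)$. By dominated convergence, $R_0(k)F\to R_0(k)(f\mu)$ at every point. Apply Fatou's lemma and divide by $\sup\Omega^2\gtrsim kL$. ∎

## 4. Proof of Theorem 1

Fix $\varepsilon_0=\min(1,(4C_0)^{-1/2})$. Let $V$ be admissible and put $\mu=|V|$. The subscripts "in" and "out" refer to restriction of the potential to $\{|x|<b\}$ and $\{|x|\ge b\}$. The measure $\mu_{\rm in}$ has mass at most $b\|V\|_{\mathcal K}$.

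By Schur's test, $T(\lambda)$ has norm at most $\|V\|_{\mathcal K}/4\pi$ on $\mathcal B$, $L^1(\mu)$ and $L^2(\mu)$. For large $c$, (1) gives
$$\sup_x\int\frac{e^{-c|x-y|}}{4\pi|x-y|}\,\mu(dy)<1.$$
By Schur's test and $TT^*$, $\mu$ has form bound less than $1$ relative to $-\Delta$. So $H$ is defined as a form sum on $H^1$.

### Step 1: lower bounds

Let $\lambda$ be real with $|\lambda|\ge\lambda_0$. By scaling and complex conjugation we may assume $\lambda=k\ge1$, after decreasing $a$ and increasing $b$ if necessary.

Let $u\in L^2(\mu)$ and $g=(1+T(k))u$. Since $V$ is real,
$$Q(uV)=\operatorname{Im}\int (T(k)u)\,\bar u\,dV=\operatorname{Im}\int g\bar u\,dV\le\|g\|\|u\|,$$
with norms in $L^2(\mu)$. Theorem 7 now gives
$$\|\Omega u\|^2\le2\|g\|^2+\tfrac12\|\Omega u\|^2+2C_0\|g\|\|u\|.$$
Consequently
$$\|u\|_{L^2(\mu)}\le\exp(Cb^5a^{-8})\,\|(1+T(k))u\|_{L^2(\mu)} . \tag{10}$$

The next two facts hold for all $\operatorname{Im}\lambda\ge0$ and $u\in\mathcal B$. First, separating the regions $|y|\ge b$ and $|x-y|<a$ in the integral defining $T(\lambda)u$ gives
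$$\|u\|_\infty\le2\|(1+T(\lambda))u\|_\infty+a^{-1}\|u\|_{L^1(\mu_{\rm in})}. \tag{11}$$
Second, for $n=1,2$,
$$g=(1+T(\lambda))u\in L^n(\mu)\quad\Longrightarrow\quad u\in L^n(\mu). \tag{12}$$
Indeed, $u=(1+T_{\rm out})^{-1}(g-T_{\rm in}u)$, and the Neumann series converges both in $\mathcal B$ and in $L^n(\mu_{\rm out})$.

Now let $u\in\mathcal B$, $g=(1+T(k))u$ and $u_1=(1+T_{\rm out})^{-1}g$. Then $\|u_1\|_\infty\le2\|g\|_\infty$ and
$$(1+T(k))(u-u_1)=-T_{\rm in}u_1\in L^2(\mu).$$
Apply (12) and (10) to $u-u_1$, and then (11) to $u$. This gives
$$\|u\|_\infty\le\exp(Cb^5a^{-8})\,\|(1+T(k))u\|_\infty. \tag{13}$$

### Step 2: invertibility and boundary values

A *kernel operator* on $\mathcal B$ is one of the form $u\mapsto\int u(y)A(x;dy)$, where the measures $A(x;\cdot)$ have uniformly bounded total variation.

Cut off the kernel of $R_0(\lambda)$ continuously so that it vanishes near the diagonal and is unchanged for $|x-y|\ge a$. On $\mathbb R^3\times\{|y|\le b\}$ the result is continuous and vanishes at infinity. It is therefore a uniform limit of finite sums of products. By (1), $T(\lambda)$ is a kernel operator of norm less than $1$ plus a finite-rank kernel operator.

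So $1+T(\lambda)$ is invertible whenever it is injective, and its inverse is then a kernel operator. By (13), this applies to every real $\lambda_*\ne0$. It also applies to $\lambda_*=0$ if zero is regular.

Fix such a $\lambda_*$. Suppose that $\lambda_n\to\lambda_*$ with $\operatorname{Im}\lambda_n\ge0$, that $(u_n)$ is bounded in $\mathcal B$, and that $(1+T(\lambda_n))u_n\to g$ pointwise. By dominated convergence, $(1+T(\lambda_*))u_n\to g$ pointwise and boundedly. A second use of dominated convergence gives
$$u_n\to(1+T(\lambda_*))^{-1}g\quad\text{pointwise}.$$

Take $g=0$. Together with (11), this excludes sequences with $\|u_n\|_\infty=1$ and $\|(1+T(\lambda_n))u_n\|_\infty\to0$. Thus $(1+T(\lambda))^{-1}$ exists and is bounded near $\lambda_*$ in the closed upper half-plane. The same observation then shows that $R(\lambda)f\to R(\lambda_*)f$ pointwise and boundedly, for $f\in C_c^\infty$.

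For such $\lambda$ with $\lambda^2\notin\mathbb R$, put $u=R(\lambda)f$. By (2) and (12), $u\in L^2(\mu)$. So $uV\in H^{-1}$ and $u=R_0(\lambda)(f-uV)\in H^1$. The mollifications of $u$ converge to $u$ everywhere, so $u$ agrees $\mu$-almost everywhere with its $H^1$ trace. Hence $u=(H-\lambda^2)^{-1}f$.

Stone's formula now proves (a). It also shows that the spectral measure on $(0,\infty)$, in the variable $\lambda=\sqrt E$ and paired with test functions, is
$$\frac{\lambda}{\pi i}D(\lambda)\,d\lambda,\qquad D(\lambda)=R(\lambda)-R(-\lambda). \tag{14}$$
If zero is regular, then $\lambda^2\langle R(\lambda)f,f\rangle\to0$ as $\lambda^2\to0$ along the imaginary axis. So $\ker H=0$ in that case.

### Step 3: pointwise domination

Let $\mathcal U$ be the space of measurable families $A(x;dy,dt)$ of complex measures on $\mathbb R^3\times\mathbb R$, normed by the supremum over $x$ of the total variation. They act by
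$$(Ah)(t,x)=\int h(t-s,y)\,A(x;dy,ds),$$
and form a unital Banach algebra under composition. Kernel operators are the elements supported on $t=0$. The map $A\mapsto\hat A(\lambda)=\int e^{i\lambda t}A(\cdot\,;\cdot,dt)$ is a homomorphism into the kernel operators. Write $|A|(x;dy)$ for the total variation of $A$, integrated in $t$.

**Lemma 8.** *Let*
$$\mathsf T(x;dy,dt)=\frac{V(dy)}{4\pi|x-y|}\,\nu_{|x-y|}(dt),$$
*where either $\nu_r=\delta_r$, or $\nu_r=e^{i\lambda r}\delta_0$ for a fixed real $\lambda$. Suppose $U=(1+\mathsf T)^{-1}$ exists in $\mathcal U$. Then*
$$|U|(x;dz)\le\|U\|\delta_x(dz)+\|U\|^2\frac{\mu(dz)}{|x-z|},\qquad|tU|(x;dz)\le\|U\|^2\mu(dz),$$
*and*
$$\int\frac{|U|(x;dz)}{|z-y|}\le\frac{\|U\|+2\|U\|^2\|V\|_{\mathcal K}}{|x-y|}. \tag{15}$$

*Proof.* The operators $T(\lambda)$ are symmetric for the bilinear form $\int u_1u_2\,dV$ on $L^2(\mu)$. By (12), every Fourier transform of $U$ is then symmetric on bounded, compactly supported functions. By uniqueness of Fourier transforms, the measure $V(dx)U(x;dz,dt)$ is symmetric in $(x,z)$. So is its total variation, and hence
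$$\int\mu(dw)\,|U|(w;dz)\le\|U\|\,\mu(dz). \tag{16}$$

Let $\ell$ be a bounded $1$-Lipschitz function on $\mathbb R^3$. Then $[\ell,U]=U[\mathsf T,\ell]U$ and $|[\mathsf T,\ell]|(x;dw)\le\mu(dw)$. By (16),
$$|\ell(x)-\ell(z)|\,|U|(x;dz)\le\|U\|^2\mu(dz).$$
Take $\ell=\min(|\cdot-x|,n)$ and let $n\to\infty$. This gives the first bound.

Similarly, for real $\theta$,
$$(e^{i\theta t}-1)U=-(e^{i\theta t}U)\big((e^{i\theta t}-1)\mathsf T\big)U.$$
The middle factor is dominated by $|\theta|\mu$. Use (16), divide by $|\theta|$, and apply Fatou's lemma as $\theta\to0$. This gives the second bound.

Finally, (15) follows from the first bound and the inequality
$$\frac{|x-y|}{|x-z||z-y|}\le\frac1{|x-z|}+\frac1{|z-y|}.\qquad∎$$

Part (b) of Theorem 1 follows from (13) and (15), with $\nu_r=e^{i\lambda r}\delta_0$. If zero is regular, Step 2 also bounds $(1+T(\lambda))^{-1}$ near $0$. This gives the first assertion of (c).

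For the second assertion, use the identity
$$(1+T(\lambda))D(\lambda)f=\big(R_0(\lambda)-R_0(-\lambda)\big)\big(f-VR(-\lambda)f\big).$$
The last measure has total variation $O(\|f\|_1)$, so $\|D(\lambda)f\|_\infty\lesssim|\lambda|\|f\|_1$. For $\lambda>0$ the form $i^{-1}D(\lambda)$ is nonnegative. Cauchy–Schwarz therefore gives
$$|\langle D(\lambda)f,g\rangle|^2\lesssim\lambda\,|\langle D(\lambda)f,f\rangle|\,\|g\|_1^2.$$
By (14) and Plancherel's theorem, $\|\langle S(t)f,g\rangle\|_{L^2_t}\lesssim\|f\|_2\|g\|_1$. Letting $g$ run through approximate identities completes the proof of Theorem 1. ∎

## 5. Inversion in the time variable

Assume the hypotheses of Theorem 2. For a measure $W$, put
$$\mathsf T_W(x;dy,dt)=\frac{W(dy)}{4\pi|x-y|}\,\delta_{|x-y|}(dt).$$
Then $\|\mathsf T_W\|=\|W\|_{\mathcal K}/4\pi$ and $\hat{\mathsf T}_V(\lambda)=T(\lambda)$.

We use the fractal restriction theorem of Du and Zhang [7], in the form recorded in [8, Section 4]. If $V_1$ has dimension $\alpha\in(3/2,3]$ and $\beta<2\alpha/3$, then
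$$\int_{S^2}|\widehat{hV_1}(s\omega)|^2d\omega\lesssim\langle s\rangle^{-\beta}\|h\|^2_{L^2(|V_1|)} . \tag{17}$$
Fix such a $\beta>1$. When $V_1$ is a bounded function, which suffices for $V\in\mathcal K_0$, (17) is the classical trace lemma.

**Lemma 9.** *There is $c=c(\beta)>0$ such that, for every compactly supported $\nu\ge0$ of finite Kato norm and all real $\lambda$,*
$$\|R_0(\lambda)(hV_1)\|_{L^2(\nu)}\lesssim_{\nu,V_1}\langle\lambda\rangle^{-c}\|h\|_{L^2(|V_1|)} .$$

*Proof.* By (2) and conjugation we may assume $\lambda\ge2$. Multiply the kernel by a radial $\chi\in C_c^\infty$ that equals $1$ on a centred ball containing $\operatorname{supp}\nu-\operatorname{supp}V_1$. The Fourier transform of the product is
$$\frac{\Psi(\lambda+|\xi|)-\Psi(\lambda-|\xi|)}{2i|\xi|},\qquad\Psi(s)=\int_0^\infty\chi(r)e^{isr}dr .$$
Since $|\Psi|\lesssim\langle s\rangle^{-1}$ and $|\Psi'|\lesssim\langle s\rangle^{-2}$, this is $O(1/d)$, where $d(\xi)=\big||\xi|^2-\lambda^2\big|+\lambda$.

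By (17) and polar coordinates,
$$\int|\widehat{hV_1}|^2\,\frac{d\xi}{d(\xi)}\lesssim\lambda^{1-\beta}\log\lambda\ \|h\|^2_{L^2(|V_1|)}.$$
By (2) and (3), summed over dyadic $\eta$ between $\lambda$ and $4\lambda^2$,
$$\int|\widehat{g\nu}|^2\,\frac{d\xi}{d(\xi)}\lesssim\log\lambda\ \|g\|^2_{L^2(\nu)}.$$
Parseval's identity and Cauchy–Schwarz give the claim for any $c<(\beta-1)/2$. ∎

**Proposition 10.** *The element $1+\mathsf T_V$ is invertible in $\mathcal U$.*

*Proof.* Let $\Sigma=\operatorname{supp}V_1$ and
$$A=1_\Sigma(1+\mathsf T_{V_2})^{-1}\mathsf T_{V_1},$$
where the inverse is a Neumann series. Recall that $1+XY$ is invertible if and only if $1+YX$ is, and note that $\mathsf T_{V_1}=\mathsf T_{V_1}1_\Sigma$. So it suffices to invert $1+A$. By the same identities and Section 4, every $1+\hat A(\lambda)$ with $\lambda\in\mathbb R$ has a kernel operator as its inverse.

*Approximation.* For every compact set $\Sigma'$,
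$$\sup_{x\in\Sigma'}\int_{|y|>R}\frac{|V_2|(dy)}{|x-y|}\to0\qquad(R\to\infty).$$
Truncate the Neumann series, and then truncate its factors from left to right. This shows that $A$ is a norm limit of linear combinations of *words*
$$1_\Sigma\mathsf T_{W_1}\cdots\mathsf T_{W_n}\mathsf T_{V_1},$$
where the $W_i$ are restrictions of $V_2$ to balls. Each word has compact support in $t$.

*Continuity under translation.* Fix $N$ with $(N-2)c\ge3$. We claim that the time translates of $A^N$ are norm continuous. It suffices to prove this for a product $\Pi$ of $N$ words.

Up to an error $O(\delta^{\alpha-1})$ in norm, we may restrict the first and last factors $\mathsf T_{V_1}$ of $\Pi$ to $|x-y|>\delta$. These two factors then have bounded densities with respect to $V_1$.

Let $\nu$ be the sum of the total variations of all the measures that occur in $\Pi$. After taking Fourier transforms, all factors are bounded on $L^2(\nu)$ and on $\mathcal B$. The first truncated factor maps $L^2(\nu)$ to $\mathcal B$. By Lemma 9, $N-2$ of the factors between the truncated ones have norm $O(\langle\lambda\rangle^{-c})$ on $L^2(\nu)$. Hence
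$$\hat\Pi(\lambda)(x;dy)=\kappa(\lambda,x,y)\,V_1(dy),\qquad|\kappa|\lesssim\langle\lambda\rangle^{-3}.$$
So $\Pi$ has a density with respect to $V_1(dy)\,dt$ that is uniformly Lipschitz in $t$ and supported in a fixed interval. The claim follows.

*Local inverses.* Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. By the claim, the element $Z$ with
$$\hat Z=(1-\chi(\lambda/\Lambda))(-\hat A)^N$$
has norm less than $1$ for large $\Lambda$. The Fourier transform of $(1-Z)^{-1}\sum_{n<N}(-A)^n$ equals $(1+\hat A)^{-1}$ for $|\lambda|\ge2\Lambda$.

For $\lambda_*\in\mathbb R$, define $Z_\delta$ by
$$\hat Z_\delta(\lambda)=\chi\big((\lambda-\lambda_*)/\delta\big)\big(\hat A(\lambda)-\hat A(\lambda_*)\big).$$
Since $\|\check\chi(\cdot-\delta t)-\check\chi\|_1\lesssim\min(1,\delta|t|)$, we have $\|Z_\delta\|\lesssim\|\min(1,\delta|t|)A\|$. This tends to $0$ by the approximation above. So $1+\hat A(\lambda_*)+Z_\delta$ is invertible in $\mathcal U$ for small $\delta$. The Fourier transform of its inverse equals $(1+\hat A)^{-1}$ near $\lambda_*$.

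A finite smooth partition of unity in $\lambda$ combines these local inverses into an inverse of $1+A$. ∎

## 6. Proofs of Theorem 2 and Corollary 3

Let $U=(1+\mathsf T_V)^{-1}$. For $f\in C_c^\infty$, put
$$h(t,x)=1_{\{t>0\}}\frac t{4\pi}\int_{S^2}f(x+t\omega)\,d\omega.$$
The Fourier transform of $h$ in time is $R_0(\lambda)f$, so that of $Uh$ is $R(\lambda)f$. By (14), the Fourier transform of $S(t)f$ is $D(\lambda)f$. Therefore
$$S(t)f=(Uh)(t)-(Uh)(-t),\qquad\dot S(t)f=(Uh_t)(t)+(Uh_t)(-t), \tag{18}$$
where $h_t=\partial_th$.

**Proof of Theorem 2(a).** By (18), $S(\cdot,x,y)$ is the measure
$$G(\cdot,x,y)=\int U(x;dz,\cdot)*\frac{\delta_{|z-y|}}{4\pi|z-y|}$$
minus its reflection in $t$. By (15), $\|G\|\lesssim|x-y|^{-1}$. By Lemma 8,
$$\|tG\|\le\int|U|(x;dz)+\int\frac{|tU|(x;dz)}{|z-y|}\lesssim1 .$$

Pair $\cos(t\sqrt H)H^{-1}P_+$ with test functions. By (14), the bound $\|D(\lambda)\|_{L^1\to L^\infty}\lesssim|\lambda|$ and the Riemann–Lebesgue lemma, the pairing is well defined and tends to $0$ as $t\to\infty$. It is even in $t$, and its derivative is the pairing of $-S(t)$. Thus
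$$K(t,x,y)=\int_{s>|t|}S(ds,x,y).$$
The bounds for $K$ follow from those for $S$.

**Proof of Theorem 2(b).** By Lemma 8, the pair of bounds
$$\|u(\cdot,x)\|_{L^n_t}\lesssim Ig(x),\qquad\|tu(\cdot,x)\|_{L^n_t}\lesssim\|g\|_1\qquad\text{for all }x \tag{19}$$
passes from $u$ to $Uu$. The first uses (15). The second uses $t(Uu)=U(tu)+(tU)u$.

For $t>0$,
$$h_t=\frac1{4\pi}\int_{S^2}(f+t\omega\cdot\nabla f)(x+t\omega)\,d\omega=-\frac1{4\pi}\int_{|x-y|>t}\frac{\Delta f(y)}{|x-y|}\,dy .$$
Along each ray, $\int_0^\infty t^j|f|\,dt\le\int_0^\infty t^{j+1}|\nabla f|\,dt$ for $j=0,1$. So the first formula gives (19) for $(u,g,n)=(h_t,\nabla f,1)$. Integration from $t=\infty$ then gives (19) for $(h,\nabla f,\infty)$.

The second formula gives (19) for $(h_t,\Delta f,\infty)$. It also gives $\|h_t\|_{L^1_t}+\|h\|_{L^\infty_t}\lesssim\|\Delta f\|_1$ uniformly in $x$, and $U$ preserves such bounds. Now use (18).

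**Proof of Theorem 2(c).** For $\operatorname{Re}z>0$,
$$e^{-zH}P_+=\frac1{4\sqrt\pi\,z^{3/2}}\int_{\mathbb R}s\,e^{-s^2/(4z)}S(s)\,ds .$$
By (a), this has norm $O(|z|^{-3/2})$ from $L^1$ to $L^\infty$. Let $z\to it$. ∎

**Proof of Corollary 3.** Every real $V\in\mathcal K_0$ is admissible and has the decomposition required in Theorem 2, with $\alpha=3$. Its negative spectrum consists of finitely many eigenvalues, with bounded eigenfunctions [4]. So Theorems 1 and 2 give the absence of positive eigenvalues and, when zero is regular, the estimates with $P_+=P_c$.

For the remaining assertions, let $u\in\mathcal B$ satisfy $(1+T(0))u=0$. By (12), $u\in L^1(\mu)\cap L^2(\mu)$.

Suppose first that $S(t)f\in L^\infty_xL^1_t$ for every $f\in C_c^\infty$. Then
$$w_c=(H+c^2)^{-1}f=\int_0^\infty e^{-ct}S(t)f\,dt+(H+c^2)^{-1}(1-P_+)f$$
is bounded in $L^\infty$ as $c\downarrow0$. Integrating $(1+T(ic))w_c=R_0(ic)f$ against $uV$ gives
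$$\int w_c\,\big(T(ic)-T(0)\big)u\,dV=\int f\,T(ic)u\,dx .$$
By dominated convergence, the left side tends to $0$ and the right side tends to $-\int fu\,dx$. So $u=0$ almost everywhere, and then $u=-T(0)u=0$ everywhere. Thus zero is regular.

Suppose instead that $\theta=\|V_-\|_{\mathcal K}/4\pi<1$. Put
$$\mathcal D=\int(T(0)u)\,\bar u\,dV\ge0,\qquad \mathcal N=\int|u|^2dV_-.$$
Then $\mathcal D=-\int|u|^2dV\le\mathcal N$. The Cauchy–Schwarz inequality for the Coulomb energy and (2) give
$$\mathcal N=-\int(T(0)u)\,\bar u\,dV_-\le(\theta\,\mathcal D\,\mathcal N)^{1/2}\le\theta^{1/2}\mathcal N .$$
Hence $\mathcal N=\mathcal D=0$. So $uV=0$ and $u=0$, and zero is regular. ∎

## References

1. M. Beceanu, M. Goldberg, *Schrödinger dispersive estimates for a scaling-critical class of potentials*, Comm. Math. Phys. 314 (2012).
2. M. Beceanu, M. Goldberg, *Strichartz estimates and maximal operators for the wave equation in $\mathbb R^3$*, J. Funct. Anal. 266 (2014).
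3. M. Beceanu, M. Goldberg, *Spectral multipliers and wave propagation for Hamiltonians with a scalar potential*, arXiv:2207.02987.
4. M. Beceanu, M. Goldberg, *Spectral multipliers II: elliptic and parabolic operators and Bochner–Riesz means*, arXiv:2308.09606.
5. F. Cardoso, G. Vodev, *Uniform estimates of the resolvent of the Laplace–Beltrami operator on infinite volume Riemannian manifolds II*, Ann. Henri Poincaré 3 (2002).
6. K. Datchev, *Quantitative limiting absorption principle in the semiclassical limit*, Geom. Funct. Anal. 24 (2014).
7. X. Du, R. Zhang, *Sharp $L^2$ estimates of the Schrödinger maximal function in higher dimensions*, Ann. of Math. 189 (2019).
8. M. B. Erdoğan, M. Goldberg, W. R. Green, *Strichartz estimates for the Schrödinger equation with a measure-valued potential*, arXiv:1908.02903.
9. M. Goldberg, *Dispersive estimates for Schrödinger operators with measure-valued potentials in $\mathbb R^3$*, arXiv:1108.0948.
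10. A. D. Ionescu, D. Jerison, *On the absence of positive eigenvalues of Schrödinger operators with rough potentials*, Geom. Funct. Anal. 13 (2003).
11. H. Koch, D. Tataru, *Carleman estimates and absence of embedded eigenvalues*, Comm. Math. Phys. 267 (2006).
12. E. Sawyer, *Unique continuation for Schrödinger operators in dimension three or less*, Ann. Inst. Fourier 34 (1984).
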